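\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\bF}{\mathbb F}\newcommand{\bQ}{\mathbb Q}\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}\newcommand{\fm}{\mathfrak m}
\newcommand{\w}{\wedge}\newcommand{\LK}{L_{K(1)}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\can}{\mathrm{can}}
\DeclareMathOperator{\Fib}{Fib}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
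\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\THH}{THH}\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\title{K-theoretic Tate-Poitou duality for all arithmetic schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a duality theorem for every separated scheme of finite type over $\bZ$ and every prime $p$. It identifies compactly supported Selmer K-theory with the desuspended $\bZ_p$-Anderson dual of the Selmer K-theory of coherent sheaves. The scheme may be singular or non-proper, and $p$ need not be invertible on it. For rings of $p$-integers this is the K-theoretic Tate-Poitou duality of Blumberg-Mandell and Cho. As applications, the Selmer K-theory of a regular proper scheme is self-dual, and the fiber of the cyclotomic trace of any proper scheme is determined in high degrees by its G-theory.
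\end{abstract}

\maketitle

\section{Introduction}

The $K(1)$-localization of algebraic K-theory is assembled from \'etale cohomology \cite{Th}, so the duality theorems of arithmetic should have counterparts among spectra. These counterparts are useful in topology because they describe the fiber of the cyclotomic trace.

Fix a prime $p$. For a scheme $X$ proper over $\bZ$ or $\bZ[\frac1p]$, consider the completion map
\[\kappa_X\colon \LK K(X[\tfrac1p])\to \LK K(X_{\bQ_p}).\]
Write $I_{\bZ_p}$ for the $\bZ_p$-Anderson dual.

\begin{theorem}[\cite{BM} for $p$ odd, \cite{Cho} for $p=2$]\label{old}
If $X=\Spec\cO_F$ for a number field $F$, there is a canonical equivalence $\Fib(\kappa_X)\simeq\Sigma^{-1}I_{\bZ_p}\LK K(X[\frac1p])$.
\end{theorem}

Braunling \cite{Br} extended this, for odd $p$, to schemes smooth and proper over a ring of $S$-integers containing $\frac1p$. He names the removal of properness, the weakening of smoothness and the prime $2$ as further problems. None of these theorems sees the fiber of $X$ over $p$.

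Our purpose is to remove all of these restrictions. The theory that does see the fiber over $p$ is Clausen's Selmer K-theory \cite{Cl}, which we use in its $p$-complete form
\[K^{\Sel}=\LK K\times_{\LK\TC}\TC .\]
On schemes it is essentially \'etale K-theory \cite[Theorem 1.1]{CM}, and it equals $\LK K$ when $p$ is invertible. Let $\Coh(U)$ be the bounded derived $\infty$-category of coherent sheaves on $U$, and put $G^{\Sel}(U)=K^{\Sel}(\Coh(U))$.

If $U$ is separated and of finite type over $\bZ$, choose an open immersion $U\subset X$ with $X$ proper over $\bZ$. Let $Z_1\subset Z_2\subset\cdots$ be the infinitesimal neighborhoods of the complement. As in \cite{KST} for K-theory, define
\[K^{\Sel}_c(U)=\Fib\big(K^{\Sel}(X)\to\lim\nolimits_n K^{\Sel}(Z_n)\big).\]

\begin{theorem}[K-theoretic Tate-Poitou duality for arithmetic schemes]\label{main}
For every prime $p$ and every separated scheme $U$ of finite type over $\bZ$, there is a canonical equivalence
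\[K^{\Sel}_c(U)\simeq\Sigma^{-1}I_{\bZ_p}G^{\Sel}(U).\]
When $U$ is proper, it is adjoint to the composite
\[K^{\Sel}(U)\w G^{\Sel}(U)\to G^{\Sel}(U)\to K^{\Sel}(\bZ)\xrightarrow{\tr}\Sigma^{-1}I_{\bZ_p}\bS\]
of the module structure, the pushforward, and the duality class of Definition \ref{trace}.
\end{theorem}

\begin{corollary}\label{self}
If $X$ is regular and proper over $\bZ$, with any reduction at $p$, then $K^{\Sel}(X)\simeq\Sigma^{-1}I_{\bZ_p}K^{\Sel}(X)$.
\end{corollary}

The theorem is glued from two halves. The first is the case $U=X[\frac1p]$, and it contains Theorem \ref{old}.

\begin{theorem}\label{away}
If $X$ is proper over $\bZ[\frac1p]$, the pairing of K-theory with G-theory gives an equivalence $\Fib(\kappa_X)\simeq\Sigma^{-1}I_{\bZ_p}\LK G(X)$.
\end{theorem}

The second half is a local duality theorem at $p$.

\begin{theorem}\label{at}
If $X$ is proper over $\bZ$, the corresponding pairing gives an equivalence
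\[\TC(X)\simeq\Sigma^{-1}I_{\bZ_p}\Fib\big(\TC(\Coh X)\to\LK\TC(\Coh X)\big).\]
\end{theorem}

For $X=\Spec\bZ$ this is due to Clausen \cite[\S1.3]{Cl}. Its cohomological relatives are Sato's duality for semistable schemes \cite{Sa} and the Bhatt-Lurie duality for $F$-gauges over $\bZ_p$ \cite{Bh}. We use neither.

\begin{corollary}\label{fiber}
If $X$ is proper over $\bZ$, there is a canonical map
\[\Fib\big(K(X)^\w_p\to\TC(X)\big)\to\Sigma^{-1}I_{\bZ_p}\LK G(X[\tfrac1p])\]
which is an isomorphism on $\pi_n$ for $n\ge\dim X+2$.
\end{corollary}

The main obstacle lies at $p$. Topological Hochschild homology does not satisfy d\'evissage, and $\THH(\Coh X)$ need not be bounded below when $X$ is singular. We show that a weaker form of d\'evissage does hold, together with a form of the Segal conjecture. Both come from filtering a local ring by the powers of its maximal ideal. They reduce a duality statement for $\THH$ to the case of $\bF_p$, and duality for $\TC$ follows from it.

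Several ideas are borrowed. We obtain dualizing objects by representability, as in \cite{Ne}. The use of filtered $\THH$ to prove a Segal conjecture follows Hahn-Wilson \cite{HW}. For the Segal conjecture relative to $\THH(\bZ)$ compare \cite{Mao}, and \cite{Ka} over a field. Lemma \ref{graded}(c) is a form of Koszul duality for Hochschild homology \cite{JM,Ca}. Theorem \ref{thhdual} is an absolute analogue of the description of $\HH(\Coh X)$ by the dualizing complex of the loop space \cite{BZN}, and is related to the Gorenstein duality of \cite{Gr}. We do not refine our pairing to the motivic filtration, and we do not treat Braunling's model by locally compact modules.

Section \ref{s2} constructs the duality class, and Section \ref{s3} proves Theorem \ref{away}. Section \ref{s4} studies $\THH$ of coherent sheaves. Section \ref{s5} proves Theorem \ref{at} and then the main theorem.

\section{Selmer K-theory and construction of the duality class}\label{s2}

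In this section we fix notation, identify $\Fib(\kappa_X)$ inside Selmer K-theory, and extend the duality class of Theorem \ref{old} to $K^{\Sel}(\bZ)$.

\subsection{Conventions}
A \emph{$p$-equivalence} is a map that is an equivalence mod $p$. Write $Y/p^\infty=Y\w M_{\bZ/p^\infty}$ and
\[DY=\Sigma^{-1}I_{\bZ_p}Y=\Sigma^{-1}I_{\bQ/\bZ}(Y/p^\infty).\]
The spectrum $DY$ is $p$-complete, and $(DY)/p\simeq\Sigma^{-1}I_{\bQ/\bZ}(Y/p)$. A map $Y\to D\bS$ is the same as a character of $\pi_{-1}(Y/p^\infty)$. If $Y$ is a module over an $E_\infty$ ring $A$, such a map extends to an $A$-linear map $A\to DY$.

Let $W$ be the cofiber of a $v_1$-self map of $M_{\bZ/p}$. A \emph{$W$-equivalence} is a map that becomes an equivalence after smashing with $W$. Put $CY=Y\w\Fib(\bS_{(p)}\to L_1\bS)$. We have $(\LK Y)/p\simeq (L_1Y)/p\simeq v_1^{-1}Y/p$ \cite{Bou}. This has three consequences:
\begin{itemize}
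\item $CY$ is $p$-equivalent to $\Fib(Y\to\LK Y)$;
\item $C$ carries $W$-equivalences to $p$-equivalences;
\item a $K(1)$-equivalence that is also a $W$-equivalence is a $p$-equivalence.
\end{itemize}
Modules over $\bZ$, and spectra that are bounded above mod $p$, are $K(1)$-acyclic.

Let $\bT$ be the circle group and $R=\THH(\bZ)$. For a small $\bZ$-linear stable $\infty$-category $\cC$, the spectrum $M=\THH(\cC)$ is an $R$-module in cyclotomic spectra \cite{NS}. Whether or not $M$ is bounded below, we define
\[\TC(M)=\Fib\big(\varphi-\can\colon M^{h\bT}\to(M^{tC_p})^{h\bT}\big)^\w_p .\]
We abbreviate $\cK=\LK K$ and $\cG=\LK G$. The square defining $K^{\Sel}$ is a square of lax symmetric monoidal localizing invariants. The projection $K^{\Sel}\to\cK$ is a $K(1)$-equivalence, and $K^{\Sel}\to\TC$ is a $W$-equivalence.

\subsection{The fiber of the completion map}
Put $\Phi=\Fib(K^{\Sel}\to\TC)=\Fib(\cK\to\LK\TC)$. The following comparison is standard.

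\begin{lemma}\label{phi}
For $X$ proper over $\bZ$ we have $\LK\TC(X)\simeq\cK(X_{\bQ_p})$ and $\Phi(X)\simeq\Fib(\kappa_X)$.
\end{lemma}

\begin{proof}
For $\bZ$-linear $\cC$ we have $\cK(\cC)\simeq\cK(\cC[\frac1p])$ by \cite[Theorem 1.1]{BCM}, and $\TC(\cC)\simeq\TC(\cC\otimes\bZ_p)$. So it suffices to show $\Phi(X_{\bZ_p})/p=0$.

The presheaf $\Phi/p$ is an \'etale hypersheaf on $X_{\bZ_p}$ \cite[Theorem 7.14]{CM}. By \cite{CMM}, the fiber of $K/p\to\TC/p$ commutes with filtered colimits of rings, and it vanishes on strictly henselian local rings of residue characteristic $p$. Hence the homotopy sheaves of $\Phi/p$ vanish on the special fiber. By proper base change, the $E_2$-page of the descent spectral sequence is zero.
\end{proof}

The maps in this proof are lax monoidal transformations of functors of $\cC$. They therefore respect the pairings induced by $\Perf(X)\otimes\Coh(X)\to\Perf(\bZ)$.

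\subsection{Construction of the duality class}
Thomason's spectral sequence gives an inclusion of $H^2(\bQ_p;\bQ_p/\bZ_p(1))$ in $\pi_0(\cK(\bQ_p)/p^\infty)$. The boundary map restricts to an isomorphism
\begin{equation}\label{hasse}
\partial\colon H^2(\bQ_p;\bQ_p/\bZ_p(1))\xrightarrow{\ \cong\ }\pi_{-1}(\Phi(\bZ)/p^\infty);
\end{equation}
see \cite[\S1]{BM} and \cite[\S2.2]{Cho}. The duality class $u_\bZ\colon\Phi(\bZ)\to D\bS$ of those papers is the Hasse invariant composed with $\partial^{-1}$.

The map $\TC(\bZ)\to\TC(\bF_p)$ is an isomorphism on homotopy in degrees $\le0$. The nonzero groups in this range are $\pi_0=\bZ_p\cdot1$ and $\pi_{-1}=\bZ_p\cdot\zeta$. By naturality of descent along the unramified extensions of $\bZ_p$, the class $\zeta$ maps to a generator of the unramified characters in $\pi_{-1}\cK(\bQ_p)=H^1(\bQ_p;\bZ_p)$; see \cite[\S1.3]{Cl}.

\begin{lemma}
The map $\pi_{-1}(\Phi(\bZ)/p^\infty)\to\pi_{-1}(K^{\Sel}(\bZ)/p^\infty)$ is an isomorphism.
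\end{lemma}

\begin{proof}
It is injective because $\pi_0(\TC(\bZ)/p^\infty)$ comes from the unit. Now take an element of the target, with image $a\zeta\in\pi_{-1}(\TC(\bZ)/p^\infty)$. Its image in $\pi_{-1}(\cK(\bZ[\frac1p])/p^\infty)$ has an edge class in $H^1(\bZ[\frac1p];\bQ_p/\bZ_p)$. This character restricts to $a\zeta$ over $\bQ_p$, so it is unramified at every finite prime. It is therefore trivial, and $a=0$.
\end{proof}

\begin{definition}\label{trace}
The \emph{duality class} $\tr\colon K^{\Sel}(\bZ)\to D\bS$ is the unique extension of $u_\bZ$.
\end{definition}

\begin{lemma}\label{normal}
The composite of the pushforward $i_*\colon\TC(\bF_p)=K^{\Sel}(\bF_p)\to K^{\Sel}(\bZ)$ with $\tr$ is nonzero on the element $\zeta/p$ of order $p$ in $\pi_{-1}(\TC(\bF_p)/p^\infty)$.
\end{lemma}

\begin{proof}
Since $\TC(\bF_p)$ is $K(1)$-acyclic, $i_*$ factors through a $\TC(\bZ)$-linear map to $\Psi=\Fib(\TC(\bZ)\to\cK(\bQ_p))$. The localization sequence $K(\bF_p)\to K(\bZ_p)\to K(\bQ_p)$ maps to $\Psi\to\TC(\bZ)\to\cK(\bQ_p)$. Thus $i_*(1)=\pm\partial[p]$, where $[p]\in K_1(\bQ_p)$, and so $i_*(\zeta/p)=\pm\partial(\zeta/p\cdot[p])$.

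The product $\zeta/p\cdot[p]$ is the cup product of an unramified character of order $p$ with the Kummer class of $p$. Its Hasse invariant is nonzero \cite[XIV, \S1]{Se}. Finally, the two boundary maps $\Sigma^{-1}\cK(\bQ_p)\to K^{\Sel}(\bZ)$, through $\Psi$ and through $\Phi(\bZ)$, agree up to sign.
\end{proof}

\section{The dualizing hypersheaf away from \texorpdfstring{$p$}{p}}\label{s3}

In this section $X$ is proper over $S=\Spec\bZ[\frac1p]$. We represent the dual of compactly supported cohomology by an \'etale hypersheaf, and we show that this hypersheaf is $\cG$.

\subsection{Compact supports}
Both $\cK$ and $\cG$ are \'etale hypersheaves on $X$, by \cite{Th} and \cite[Theorem 7.14]{CM}. We use the following consequences of Gabber-Suslin rigidity. The homotopy sheaves of $\cK/p$ are $\bZ/p(n)$ in degree $2n$ and zero in odd degrees. The $p$-completed stalks of $\cK$ have homotopy ring $\bZ_p[\beta^{\pm1}]$. Up to $p$-equivalence, $\cK$ is compatible with pullback.

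For a hypersheaf $M$ and the projection $c\colon X_{\bQ_p}\to X$, put
\[\Gamma_c(X,M)=\Fib\big(\Gamma(X,M)\to\Gamma(X_{\bQ_p},c^*M)\big).\]
Then $\Gamma_c(X,\cK)$ is $p$-equivalent to $\Fib(\kappa_X)$.

Let $S'=\Spec\bZ[\frac1p,\zeta_{2p}]$, with Galois group $\Delta$ over $S$, and let $X'=X\times_SS'$. Since $S'$ is totally imaginary, the \'etale $X'$-schemes of finite type have uniformly bounded $p$-cohomological dimension. Let $v\colon V\to X$ be \'etale, separated and of finite type, and suppose it factors through $X'$. Then the cohomology of $v_!$ can be computed on $X'$. By proper base change, the descent spectral sequence takes the form
\begin{equation}\label{ss}
H^s_c(V;\bZ/p(n))\Longrightarrow\pi_{2n-s}\big(\Gamma_c(X,v_!\cK)/p\big).
\end{equation}
The groups on the left are finite, and they vanish for $s$ outside a range depending only on $X$.

Suppose in addition that $V$ is connected of Krull dimension $d$, and smooth over $S$ or over some $\bF_\ell$. Poincar\'e duality, combined with Artin-Verdier duality for $S'$ or with duality for $\bF_\ell$, gives isomorphisms
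\begin{equation}\label{av}
H^s_c(V;\bZ/p(n))^\vee\cong H^{2d+1-s}(V;\bZ/p(d-n)),
\end{equation}
natural for \'etale maps. See \cite[XVIII]{SGA4} and \cite[II.3, II.7]{Mi}.

\begin{lemma}\label{cont}
The functor $\Gamma_c(X,-)/p$ preserves colimits of $\cK$-modules. The homotopy groups of $\Gamma_c(X,\cK)/p$ are finite.
\end{lemma}

\begin{proof}
Mod $p$, sections over $X'$ and over $X_{\bQ_p}$ preserve colimits, by finiteness of cohomological dimension. If $M$ is a $\cK$-module, then $M(X')/p$ is $K(1)$-local and killed by $p^2$, so its Tate construction vanishes \cite{HS}. Thus
\[M(X)/p\simeq(M(X')/p)^{h\Delta}\simeq(M(X')/p)_{h\Delta},\]
which preserves colimits in $M$.

In the same way, $\Gamma_c(X,\cK)/p$ is both the homotopy orbits and the homotopy fixed points of $\Gamma_c(X',\cK)/p$. The latter has finite homotopy groups by \eqref{ss}. So the groups in question are both countable and profinite, hence finite.
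\end{proof}

\subsection{Identification of the dualizing hypersheaf}
By Lemma \ref{cont}, there is a $\cK$-module $\omega_X$ with
\[\Hom_\cK(M,\omega_X)\simeq D\Gamma_c(X,M).\]
In particular $\omega_X(V)=D\Gamma_c(X,v_!\cK)$. Flat pullback and proper pushforward give a trace
\[\Gamma_c(X,\cG)\to\Fib\big(\cG(X)\to\cG(X_{\bQ_p})\big)\to\Fib(\kappa_S)\xrightarrow{u_\bZ}D\bS .\]
It corresponds to a $\cK$-linear map $\alpha_X\colon\cG\to\omega_X$ between $p$-complete hypersheaves.

\begin{lemma}\label{closed}
For a closed immersion $i\colon Z\to X$ we have $i^!\alpha_X\simeq\alpha_Z$.
\end{lemma}

\begin{proof}
Let $j$ be the inclusion of the complement. Quillen's localization theorem gives a fiber sequence $i_*\cG\to\cG\to j_*j^*\cG$. By rigidity, $j_!j^*v_!\cK\to v_!\cK\to i_*(v_Z)_!\cK$ is a fiber sequence mod $p$. Dualizing gives a fiber sequence $i_*\omega_Z\to\omega_X\to j_*j^*\omega_X$. The two resulting maps $i_*\cG\to\omega_X$ correspond to the same trace, because pushforward is functorial.
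\end{proof}

\begin{lemma}\label{criterion}
Let $U\subset X$ be open, and smooth over $S$ or over some $\bF_\ell$. Suppose that for every nonempty affine \'etale $V\to U$, the class $\alpha_X(1)\in\pi_0\omega_X(V)$ is not divisible by $p$. Then $\alpha_X$ is an equivalence over $U$.
\end{lemma}

\begin{proof}
On $U$ we have $\cG=\cK$. Dualize \eqref{ss} and take the colimit over the \'etale neighborhoods of a geometric point. By \eqref{av}, only the line $s=2d+1$ survives. So the stalk of $\omega_X/p$ has homotopy $\bZ/p$ in each even degree and zero in each odd degree, as does the stalk of $\cK/p$. The map between these stalks is $\beta$-linear, and it is nonzero on $\pi_0$ by hypothesis. Hence it is an equivalence.
\end{proof}

The hypothesis for $V$ says exactly that the trace is nonzero on the image of $\pi_{-1}(\Gamma_c(X,v_!\cK)/p)$ in $\pi_{-1}(\Gamma_c(X,v_!\cK)/p^\infty)$.

\begin{proposition}\label{alpha}
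The map $\alpha_X$ is an equivalence for every $X$ proper over $S$.
\end{proposition}

\begin{proof}
\emph{Step 1: $X=S$.} For nonempty $V$, the map $v_!\bZ/p(1)\to\bZ/p(1)$ is surjective over $\bQ_p$. Since $\bQ_p$ has cohomological dimension $2$, a generator of $H^2(\bQ_p;\bZ/p(1))$ lifts to $\pi_0(\Gamma(\bQ_p,c^*v_!\cK)/p)$. The boundary of this lift has nonzero trace, by the definition of $u_\bZ$. Lemma \ref{criterion} applies.

\emph{Step 2: $X=\Spec k$ with $k$ finite of characteristic $\ell$.} The case $k=\bF_\ell$ follows from Step 1 and Lemma \ref{closed}. In particular the trace is nonzero on $\pi_{-1}(\cK(\bF_\ell)/p)$.

In general, let $g\colon\Spec k\to\Spec\bF_\ell$, and let $V$ be nonempty and \'etale over $k$. The trace for $V$ is obtained from that for $\bF_\ell$ through a map of sheaves $g_*v_!\cK\to\cK$, which is \'etale locally split surjective. For these sheaves $\pi_{-1}(\Gamma(\bF_\ell,-)/p)=H^1(\bF_\ell;\pi_0(-/p))$, and $H^1(\bF_\ell;-)$ is right exact. So Lemma \ref{criterion} applies again.

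\emph{Step 3: the general case.} We use Noetherian induction. By Lemma \ref{closed} we may assume that $X$ is reduced, and it suffices to treat some nonempty open $U\subset X$. Choose $U$ smooth over $S$ or over some $\bF_\ell$.

Suppose that $\alpha_X(1)$ is divisible by $p$ on a nonempty $V$. Then the map $\alpha_X|_V$ is divisible by $p$. Choose a closed point $x$ in the image of $V$. By Lemma \ref{closed}, the restriction of $\alpha_x$ to $V\times_Xx$ is divisible by $p$. By Step 2 it is also an equivalence between nonzero $p$-complete objects, which is impossible. Lemma \ref{criterion} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{away}]
Taking global sections in Proposition \ref{alpha} gives $\cG(X)\simeq D\Fib(\kappa_X)$. The homotopy groups of $\Fib(\kappa_X)/p$ are finite by Lemma \ref{cont}. Hence the other adjoint $\Fib(\kappa_X)\to D\cG(X)$ is an equivalence too.
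\end{proof}

\section{Topological Hochschild homology of coherent sheaves}\label{s4}

In this section we prove the Segal conjecture and the d\'evissage statement that we need for $\THH(\Coh X)$.

\subsection{Tate constructions over \texorpdfstring{$\THH(\bZ)$}{THH(Z)}}
We use two known calculations.

First, $R/p=R\w_\bZ\bF_p$ has homotopy ring $E(\lambda)\otimes\bF_p[\mu]$, with $|\lambda|=2p-1$ and $|\mu|=2p$. The Frobenius identifies $R^{tC_p}/p$ with $(R/p)[\mu^{-1}]$ \cite{BoM,Ro}.

Second, let $B$ be a smooth $\bF_p$-algebra. Then $\pi_*\THH(B)=\Omega^*_B[u]$ with $|u|=2$, and the Frobenius identifies $\THH(B)^{tC_p}$ with $\THH(B)[u^{-1}]$; see \cite{He96} and \cite[Proposition 6.6]{He18}. The image of $\mu$ in $\pi_{2p}(\THH(\bF_p)/p)=\bF_p\cdot u^p$ is nonzero, since it becomes a unit after applying $\varphi$.

For an $R$-module $M$, put
\[M^\sharp=M\w_RR^{tC_p},\qquad M^\flat=\Fib(M\to M^\sharp),\]
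where $R^{tC_p}$ is an $R$-algebra through $\varphi$. Both functors preserve colimits and $\bT$-actions. If $M$ is cyclotomic, its Frobenius extends to $\varphi^\sharp\colon M^\sharp\to M^{tC_p}$.

\begin{definition}
A $\bZ$-linear category $\cC$ is \emph{$n$-tame} if, for $M=\THH(\cC)$, the map $\varphi^\sharp$ is a $p$-equivalence and $\pi_j(M^\flat/p)=0$ for $j>n$. It is \emph{tame} if this holds for some $n$.
\end{definition}

\begin{lemma}\label{tate}
Let $M$ be an $R$-module in spectra with $\bT$-action.
\begin{enumerate}[label=(\alph*)]
\item $(M^{tC_p})^{t\bT}\w W=0$, and $M^{t\bT}\to(M^{tC_p})^{h\bT}$ is a $W$-equivalence.
\item An $R^{t\bT}$-module that is bounded below mod $p$ is zero mod $p$.
\item If $M=\colim M_i$ is a filtered colimit and the $M_i^\flat/p$ are uniformly bounded above, then $\colim M_i^{tC_p}\to M^{tC_p}$ is a $p$-equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
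The trace makes $R$ an algebra over $\Lambda=K(\bZ)$ with the trivial action. By the Quillen-Lichtenbaum theorem, $\Lambda\w W$ has finitely many nonzero homotopy groups, each killed by a power of $p$.

(a) The fiber of the map in question is a shift of $(M_{hC_p})^{t(\bT/C_p)}$. Both $M_{hC_p}$ and $M^{tC_p}$ are $\bT/C_p$-equivariant modules over $\Lambda^{hC_p}$. So it suffices to show that $(\Lambda^{hC_p})^{t(\bT/C_p)}\w W=0$. By induction on the Postnikov tower of $\Lambda\w W$, this reduces to $(\bF_p^{hC_p})^{t(\bT/C_p)}=0$. This last ring is obtained from $\pi_*\bF_p^{h\bT}=\bF_p[t]$ by inverting the Euler class of $z\mapsto z^p$, which is $pt=0$.

(b) The Tate spectral sequence of the ring $\Lambda\w\End(W)$ has finitely many rows, is killed by a power of $p$, and has $t$ central. By the Leibniz rule, $t^{\pm p^m}$ survive for large $m$. So $\Lambda^{t\bT}\w\End(W)$ has a unit of nonzero degree. If $Y$ is a module as in the statement, then $Y\w W$ is periodic and bounded below, hence zero. Then $Y/p$ is $v_1$-periodic and bounded below, hence zero.

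(c) The ring $(R^{tC_p})^{tC_p}$ is an algebra over $(R^{tC_p})^{t\bT}$, so it is $K(1)$-local mod $p$ by (a). It is also a $\bZ$-algebra, through $\varphi^{tC_p}\circ\varphi$. Hence it vanishes mod $p$, and so does its module $(M^\sharp)^{tC_p}$. Thus $(M^\flat)^{tC_p}\to M^{tC_p}$ is a $p$-equivalence, and likewise for each $M_i$. The Tate construction commutes with filtered colimits of uniformly bounded above spectra.
\end{proof}

Let $k$ be a finitely generated field of transcendence degree $d$ over $\bF_p$. By (c) and the second calculation, $\Perf(k)$ is $d$-tame and $\THH(k)^\sharp=\THH(k)[u^{-1}]$.

\subsection{The graded case}
Let $H=\bigoplus_{w\ge0}H_w$ be an ordinary commutative graded $k$-algebra, with $H_0=k$ and each $H_w$ finite dimensional. Let $E=\End_H(k)$ be the derived graded endomorphism algebra, an $E_1$-algebra over $H$. The bar resolution shows that $E$ lies in weights $\le0$ and that $E_0=k$. It also shows that $\bar E=E/k$ is perfect over $k$ in each weight, with homotopy in negative degrees.

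\begin{lemma}\label{graded}
\begin{enumerate}[label=(\alph*)]
\item $\THH(E)$ lies in weights $\le0$, and $\THH(E)_0=\THH(k)$. Each $\THH(E)_w$ is a finite extension of modules $\Sigma^j\THH(k)$ with $j\le0$.
\item The Frobenius gives equivalences $(\THH(E)_w)^\sharp\simeq(\THH(E)_{pw})^{tC_p}$. If $p\nmid w$, then $(\THH(E)_w)^{tC_p}=0$.
\item For every $\THH(k)$-module $Y$, the graded spectrum
\[\Hom_{\THH(H)}\big(\THH(k),\THH(E)\w_{\THH(k)}Y\big)\]
is concentrated in weight $0$, where it is $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Base change the cyclic bar construction of $E$ along $k^{\w(\bullet+1)}\to\THH(k)$. This presents $\THH(E)$ as the realization of
\[[n]\mapsto E^{\w(n+1)}\w_{k^{\w(n+1)}}\THH(k).\]
The layers of the skeleton filtration are $\THH(k)\w_k\big(E\otimes_k(\Sigma\bar E)^{\otimes_kn}\big)$, and the $n$th layer lies in weights $\le-n$.

(b) Make the same base change in the $p$-fold edgewise subdivision. The Frobenius is then induced by the simplicial map
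\[E^{\w(n+1)}\w_{k^{\w(n+1)}}\THH(k)^{tC_p}\to\big(E^{\w p(n+1)}\w_{k^{\w p(n+1)}}\THH(k)\big)^{tC_p}\]
coming from the Tate diagonal \cite[III.2]{NS}. In each weight the subdivided object is finitely skeletal, so its realization commutes with $(-)^{tC_p}$. It therefore suffices to prove both claims for each $n$.

As a $k$-module, $E\simeq k\w J$ for a graded spectrum $J$ that is finite in each weight. With $J'=J^{\w(n+1)}$, our map becomes
\[\THH(k)^{tC_p}\w J'\to(\THH(k)\w J'^{\w p})^{tC_p}.\]
The $C_p$-spectrum $J'^{\w p}$ is the sum of the $(J'_w)^{\w p}$, in weight $pw$, and of induced summands. The latter have zero Tate construction. Finally, $\THH(k)^{tC_p}\w Y\to(\THH(k)\w Y^{\w p})^{tC_p}$ is a transformation of exact functors of $Y$ \cite[III.1]{NS}. It is an equivalence for $Y=\bS$, hence for every finite $Y$.

(c) We repeatedly use the following remark. Suppose a graded module $N$ is built from finitely many free cells in each weight $\ge0$. On modules in weights $\le0$, the cells of weight $>w$ do not affect the weights $\ge-w$ of $\Hom(N,-)$. So $\Hom(N,-)$ commutes with tensoring by objects in weights $\le0$, over algebras in weights $\le0$. By the bar resolution, the remark applies to $\THH(k)$ over $\THH(H)$, to $H$ over $H^e=H\otimes_kH$, and to $k$ over $H$.

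We may thus take $Y=\THH(k)$. The graded spectrum in (c) is then perfect over $\THH(k)$ in each weight, and it is $\THH(k)$ in weight $0$. The vanishing of the other weights can be checked after base change along $\THH(k)\to k$. So it suffices to show $\Hom_{\HH(H)}(k,\HH(E))\simeq k$, where $\HH=\HH(-/k)$.

The $k$-linear dual $k^\vee$ of the left $E$-module $k$ is a right $E$-module. So $L=k\otimes_kk^\vee$ is a module over the $H^e$-algebra $E^e=E\otimes_kE^{\mathrm{op}}$. We have $\Hom_{H^e}(H,L)=\Hom_H(k,k)=E$ as an $E$-bimodule, and the action of $H$ through the first variable is the central action on $E$. By the remark,
\[\HH(E)=\Hom_{H^e}(H,L)\otimes_{E^e}E\simeq\Hom_{H^e}(H,L\otimes_{E^e}E)=\Hom_{H^e}(H,k^\vee\otimes_Ek).\]
This equivalence is linear over $\HH(H)=H\otimes_{H^e}H$, where the two copies of $H$ act on the two variables of $\Hom$. The right side is the coinduced module $\Hom_H(\HH(H),k^\vee\otimes_Ek)$. Using the remark once more,
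\[\Hom_{\HH(H)}(k,\HH(E))\simeq\Hom_H(k,k^\vee\otimes_Ek)\simeq k^\vee\otimes_E\Hom_H(k,k)\simeq k.\qedhere\]
\end{proof}

\subsection{The Segal conjecture and d\'evissage}
Let $B$ be a commutative ring essentially of finite type over $\bZ$. Each $\pi_n\THH(B)$ is finitely generated over $B$. Indeed, this holds for $\THH(B)\w_R\bZ=\HH(B/\bZ)$, and $\pi_nR$ is finite for $n>0$.

Consequently a connective $\THH(B)$-module $N$ with finitely generated homotopy groups is almost perfect \cite[7.2.4.17]{Lu}. On uniformly bounded above modules, $\Hom_{\THH(B)}(N,-)$ then commutes with filtered colimits, and in particular with localization. It also preserves finite generation of homotopy groups for bounded above modules.

\begin{proposition}\label{local}
Let $(B,\fm)$ be a local ring essentially of finite type over $\bZ$, whose residue field $k$ has transcendence degree $d$ over $\bF_p$. Let $\Coh_\fm(B)$ consist of the complexes with finite length homology.
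\begin{enumerate}[label=(\alph*)]
\item $\Coh_\fm(B)$ is $d$-tame.
\item The pushforward induces a $p$-equivalence
\[\THH(k)^\flat\to\Hom_{\THH(B)}\big(\THH(k),\THH(\Coh B)^\flat\big).\]
\end{enumerate}
\end{proposition}

\begin{proof}
The category $\Coh_\fm(B)$ is generated by $k$, so it is $\Perf(\End_B(k))$. The pushforward from $\Perf(k)$ is induced by the $B$-algebra map $k\to\End_B(k)$.

We work with decreasing filtrations indexed by $\bZ$. Let $\mathbf B$ be $B$ with its $\fm$-adic filtration, and put $H=\gr\mathbf B$. Place $k$ in filtration $0$, and let $\mathbf E=\End_{\mathbf B}(k)$ be the filtered endomorphism algebra. Then $\gr\mathbf E=\End_H(k)$. Since $\mathbf B$ and $k$ are generated in filtrations $\ge0$, we have $\Fil^j\mathbf E=0$ for $j>0$. The Rees algebra of $\mathbf B$ is Noetherian, so $k$ is almost perfect over $\mathbf B$. Hence $\colim_j\Fil^j\mathbf E=\End_B(k)$.

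Put $\mathbf M=\THH(\mathbf E)$ and $M_w=\Fil^{-w}\mathbf M$. Then $M_w=0$ for $w<0$, and
\[M_w/M_{w-1}=\THH(\End_H(k))_{-w},\qquad M:=\colim M_w=\THH(\Coh_\fm B).\]
The Frobenius refines to $R$-linear maps $M_w\to(M_{pw})^{tC_p}$, compatibly with the associated graded and the colimit; see \cite[Appendix A]{AMMN} and \cite[C.5.2]{HW}.

(a) By Lemma \ref{graded}(a), each $M_w^\flat/p$ has no homotopy above degree $d$, and hence neither does $M^\flat/p$. By Lemma \ref{graded}(b) and induction on $w$, each map $M_w^\sharp\to(M_{pw})^{tC_p}$ is a $p$-equivalence. Now pass to the colimit using Lemma \ref{tate}(c).

(b) Consider the map of filtered spectra
\[\THH(k)^\flat/p\to\Hom_{\THH(\mathbf B)}(\THH(k),\mathbf M^\flat/p).\]
Both sides vanish in positive filtration. The map is an equivalence on associated gradeds, by Lemma \ref{graded}(c) with $Y=\THH(k)^\flat/p$. So it is an equivalence.

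The Rees algebra is essentially of finite type over $\bZ$. As above, it follows that $\THH(k)$ is almost perfect over $\THH(\mathbf B)$. Since the $M_w^\flat/p$ are uniformly bounded above, the colimit of the right side is $\Hom_{\THH(B)}(\THH(k),M^\flat/p)$.

It remains to replace $M$ by $\THH(\Coh B)$. The cofiber of $M\to\THH(\Coh B)$ is a finite limit of modules $\THH(\Coh B)[1/f]$ with $f\in\fm$. The functor $\Hom_{\THH(B)}(\THH(k),(-)^\flat)$ vanishes on each of these.
\end{proof}

\begin{corollary}\label{tame}
If $Y$ is separated and of finite type over $\bZ$, then $\Coh(Y)$ is $(\dim Y)$-tame.
\end{corollary}

\begin{proof}
Since $\THH(\Coh Y[\frac1p])/p=0$, we may replace $\Coh(Y)$ by the subcategory supported on the fiber over $p$. Filter this subcategory by dimension of support. The successive Verdier quotients are direct sums of categories $\Coh_\fm(\cO_{Y,\eta})$. These sums are $(\dim Y)$-tame by Proposition \ref{local}(a) and Lemma \ref{tate}(c). Being $n$-tame is preserved by extensions.
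\end{proof}

\section{Construction of the pairing at \texorpdfstring{$p$}{p} and proof of duality}\label{s5}

In this section we prove a duality theorem for $\THH$, deduce Theorem \ref{at} from it, and finish the proof of the main theorem.

\subsection{The trace on \texorpdfstring{$\THH$}{THH}}
For a cyclotomic $R$-module $M$, put
\[F(M)=\Fib(\varphi\colon M\to M^{tC_p}),\qquad P(M)=(M^{tC_p})^{h\bT},\]
and let
\[a(M)=\Fib\big((\can,\varphi)\colon M^{h\bT}\to P(M)^{2}\big)=\Fib\big(\can\colon F(M)^{h\bT}\to P(M)\big).\]
After $p$-completion there is a fiber sequence
\begin{equation}\label{tcseq}
a(M)\to\TC(M)\to P(M).
\end{equation}
By Lemma \ref{tate}(a), the composite $F(M)^{t\bT}\to M^{t\bT}\to P(M)$ is a $W$-equivalence. The norm sequence therefore gives a natural $W$-equivalence
\begin{equation}\label{norm}
\Sigma F(M)_{h\bT}\to a(M).
\end{equation}
Forgetting the action, $F(M)$ is a $\bZ$-module, so the source of \eqref{norm} is $K(1)$-acyclic. After $p$-completion we thus obtain natural maps
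\[\iota\colon\Sigma F(M)\to\Sigma F(M)_{h\bT}\to C\TC(M).\]

Now let $X$ be proper over $\bZ$, and put $M_X=\THH(\Coh X)$. Pushforward and the duality class give
\[t_X\colon C\TC(M_X)\to C\TC(\bZ)\to K^{\Sel}(\bZ)\xrightarrow{\tr}D\bS .\]
By Corollary \ref{tame}, $M_X^\flat\to F(M_X)$ is a $p$-equivalence. So $t_X\circ\iota$ defines a map $\tau_X\colon\Sigma M_X^\flat\to D\bS$, that is, a character of $\pi_0(\Sigma^2M_X^\flat/p^\infty)$. These maps are compatible with proper pushforward.

\begin{lemma}\label{point}
If $k$ is a finite field of characteristic $p$, the character $\tau_{\Spec k}$ is nonzero.
\end{lemma}

\begin{proof}
The group $\pi_0(\Sigma^2\THH(k)^\flat/p^\infty)$ is a copy of $k$. The pushforward to $\bF_p$ is $\THH(\bF_p)$-linear, so on this group it is the field trace, which is surjective. We may therefore assume $k=\bF_p$.

Write $F$, $P$ and $a$ for the values on $\THH(\bF_p)$. The spectrum $F$ has homotopy $\bF_p$ in degrees $-3,-5,\dots$. By Lemma \ref{normal}, it suffices to show that each of the maps
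\[\pi_{-1}(\Sigma F/p^\infty)\to\pi_{-1}(\Sigma F_{h\bT}/p^\infty)\to\pi_{-1}(a/p^\infty)\to\pi_{-1}(\TC(\bF_p)/p^\infty)\]
is injective.

The first is injective because the homotopy orbit spectral sequence lies in odd total degrees. The second is bijective because \eqref{norm} is here a $W$-equivalence of $K(1)$-acyclic spectra. For the third, $F^{h\bT}/p^\infty$ lies in degrees $\le-2$, so the boundary map $\pi_0(P/p^\infty)\to\pi_{-1}(a/p^\infty)$ is bijective. Up to sign, its composite with the third map is the boundary map of $\varphi-\can$. This is injective, since $\varphi=\can$ on $\pi_0(\THH(\bF_p)^{h\bT}/p^\infty)=\bQ_p/\bZ_p\cdot1$ \cite[IV.4]{NS}.
\end{proof}

\subsection{Duality for \texorpdfstring{$\THH$}{THH}}
Let $\cT_X$ be the Zariski sheaf of $E_\infty$ rings $V\mapsto\THH(V)$. Its homotopy sheaves are coherent, and $\pi_0\cT_X=\cO_X$. The sheaf
\[\cF_X\colon V\mapsto\Sigma^2\THH(\Coh V)^\flat/p^\infty\]
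is a quasi-coherent $\cT_X$-module, and it is bounded above by Corollary \ref{tame}.

Global sections preserve colimits of quasi-coherent $\cT_X$-modules. So there is a quasi-coherent module $\Omega_X$ with
\[\Hom_{\cT_X}(N,\Omega_X)\simeq I_{\bQ/\bZ}\Gamma(X,N).\]
It is bounded above because $X$ has finite cohomological dimension. The character $\tau_X$ corresponds to a map $\gamma_X\colon\cF_X\to\Omega_X$. Let $\cQ_X$ be the cofiber of $\gamma_X/p$.

\begin{theorem}\label{thhdual}
For $X$ proper over $\bZ$ we have $\cQ_X=0$. Consequently $\tau_X$ induces a $p$-equivalence $\THH(X)\to D\Sigma F(M_X)$.
\end{theorem}

\begin{proof}
\emph{Step 1: d\'evissage.} Let $\eta\in X$ have residue field $k$ of characteristic $p$, and let $i\colon Z\to X$ be its reduced closure. We claim that
\begin{equation}\label{dev}
\cQ_{Z,\eta}\simeq\Hom_{\THH(\cO_{X,\eta})}(\THH(k),\cQ_{X,\eta}).
\end{equation}
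Let $i^!$ be the right adjoint of $i_*$ on quasi-coherent modules. By adjunction, $i^!\Omega_X=\Omega_Z$. Since $\tau_Z=\tau_X\circ i_*$, the map $\gamma_Z$ is the composite $\cF_Z\to i^!\cF_X\to i^!\Omega_X$. On bounded above modules, the stalk of $i^!$ at $\eta$ is the $\Hom$ in \eqref{dev}, because $i_*\cT_Z$ is almost perfect. By Proposition \ref{local}(b), $\cF_Z\to i^!\cF_X$ is a $p$-equivalence at $\eta$. This proves \eqref{dev}.

\emph{Step 2: $X=\Spec k$ with $k$ finite of characteristic $p$.} Both $\cF_X$ and $\Omega_X$ have homotopy one-dimensional over $k$ in degrees $0,-2,-4,\dots$, and zero otherwise. In both, $u$ acts bijectively between consecutive nonzero groups. The map $\gamma_X$ is $k[u]$-linear, and it is nonzero on $\pi_0$ by Lemma \ref{point}. So it is an equivalence.

\emph{Step 3: generic vanishing in characteristic $p$.} Let $Z$ be integral and proper over $\bF_p$, and let $V\subset Z$ be a nonempty smooth affine open. We show that $\cQ_Z|_V=0$. Let $e^!$ be the right adjoint of restriction along $\cT_Z\to\cO_Z$.

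The module $\cF_Z|_V$ is bounded above with coherent homotopy sheaves, since these form a shift of $\Omega^*_V[u^{\pm1}]/\Omega_V^*[u]$. So $e^!\cF_Z|_V$ has coherent homotopy sheaves. The complex $e^!\Omega_Z$ represents $N\mapsto\Hom_{\bF_p}(\Gamma(Z,N),\bF_p)$. It is therefore the Grothendieck dualizing complex of $Z$, which is coherent. Hence $e^!\cQ_Z|_V$ has coherent homotopy sheaves.

For a closed point $x\in V$, Steps 1 and 2 give
\[\Hom_{\cO_Z}(k(x),e^!\cQ_Z)\simeq\Hom_{\THH(k(x))}(k(x),\cQ_{\Spec k(x)})=0.\]
The left side is a shift of the Koszul complex of the stalk $(e^!\cQ_Z)_x$ on a regular system of parameters. Nakayama's lemma, applied to one parameter at a time, shows that this stalk is zero. Thus $e^!\cQ_Z|_V=0$. Since $e^!$ does not change the top homotopy sheaf of a bounded above module, $\cQ_Z|_V=0$.

\emph{Step 4: the general case.} Suppose $\cQ_X\ne0$. Its top homotopy sheaf is a nonzero quasi-coherent $\cO_X$-module killed by $p^2$. This sheaf has an associated point $\eta$, necessarily of characteristic $p$. For this $\eta$ the right side of \eqref{dev} has a nonzero top homotopy group. But the left side vanishes by Step 3. Hence $\cQ_X=0$.

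On global sections we obtain a $p$-equivalence $\Sigma^2M_X^\flat/p^\infty\to I_{\bQ/\bZ}\THH(X)$. The homotopy groups of $\THH(X)/p$ are finite because $X$ is proper. Dualizing gives the last statement.
\end{proof}

\subsection{Duality for \texorpdfstring{$\TC$}{TC}}

\begin{proof}[Proof of Theorem \ref{at}]
Put $A=\THH(X)$, $N=A^{h\bT}$ and $P=P(A)$. Write $M=M_X$, $F=F(M)$ and $P'=P(M)$. Let $D'=D\circ C$. This functor inverts $W$-equivalences, and it agrees with $D$ on $K(1)$-acyclic spectra. We must show that the map $\TC(A)\to D'\TC(M)$ defined by $t_X$ is an equivalence. Everything below is $p$-completed.

The ring $\TC(A)$ is the limit of the diagram of $E_\infty$ rings
\begin{equation}\label{rings}
N\xrightarrow{(\can,\varphi)}P\times P\xleftarrow{\ \mathrm{diag}\ }P,
\end{equation}
and $\TC(M)$ is the limit of the corresponding diagram of modules. Put
\[a=a(M),\qquad b=\Fib(P'\to P'\times P')\simeq\Sigma^{-1}P',\qquad c=\Sigma^{-1}(P'\times P').\]
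By stability, $\TC(M)$ is also the pushout of $a\leftarrow c\to b$. Hence $D'\TC(M)$ is the limit of
\begin{equation}\label{mods}
D'a\to D'c\leftarrow D'b,
\end{equation}
which is a module over the diagram \eqref{rings}. The point $t_X$ of this limit determines a map of modules from \eqref{rings} to \eqref{mods}, whose limit is the map in question. We show that its three components are equivalences.

By \eqref{norm}, there is an $N$-linear equivalence
\[D'a\simeq D(\Sigma F_{h\bT})=(D\Sigma F)^{h\bT}.\]
The image of $t_X$ here is an equivariant $A$-linear map $A\to D\Sigma F$. Its underlying map is the equivalence of Theorem \ref{thhdual}. The component $N\to D'a$ is obtained from it by taking homotopy fixed points, so it is an equivalence.

Up to signs, the other two components consist of copies of a single $P$-linear map $\psi\colon P\to D'\Sigma^{-1}P'$. Projecting to the first factor of $P\times P$ gives a commutative square
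\[\begin{array}{ccc}
N&\xrightarrow{\ \simeq\ }&D'a\\
{\scriptstyle\can}\downarrow&&\downarrow\\
P&\xrightarrow{\ \pm\psi\ }&D'\Sigma^{-1}P'.
\end{array}\]
Since $A$ is bounded below, $P\simeq A^{t\bT}$ \cite[II.4.2]{NS}. So the fiber of the left map is $\Sigma A_{h\bT}$, which is bounded below. The fiber of the right map is $D'(F^{h\bT})$. Now $F/p$ is bounded above by Corollary \ref{tame}, and hence so is $F^{h\bT}/p$. Thus $D'(F^{h\bT})=D(F^{h\bT})$ is bounded below mod $p$.

It follows that the cofiber of $\psi$ is bounded below mod $p$. It is a module over $P$, and so over $R^{t\bT}$. By Lemma \ref{tate}(b), it vanishes.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
First let $X$ be proper over $\bZ$. Let $\delta_X\colon K^{\Sel}(X)\to DG^{\Sel}(X)$ be the $K^{\Sel}(X)$-linear map defined by the pushforward and $\tr$. Consider the two fiber sequences
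\begin{gather*}
\Phi(X)\to K^{\Sel}(X)\to\TC(X),\\
D\cG(X)\to DG^{\Sel}(X)\to DC\TC(M_X).
\end{gather*}
The last term of the second sequence is a $\TC(X)$-module. So $\delta_X$ covers the $\TC(X)$-linear map defined by $t_X$, which is an equivalence by Theorem \ref{at}.

Since $\Phi(X)$ is $K(1)$-local, the spectrum of maps from $\Phi(X)$ to $DC\TC(M_X)$ is zero. Hence the restriction of $\delta_X$ to $\Phi(X)$ has a unique lift to $D\cG(X)$. The square defining $K^{\Sel}$ is multiplicative and $\tr$ extends $u_\bZ$, so one such lift is adjoint to
\[\Phi(X)\w\cG(X)\to\Phi(\bZ)\xrightarrow{u_\bZ}D\bS .\]
By Lemma \ref{phi} and the equivalence $\cG(X)\simeq\cG(X[\frac1p])$, this is the equivalence of Theorem \ref{away} for $X[\frac1p]$. Therefore $\delta_X$ is an equivalence.

Now let $U\subset X$ be open, with complement $Z$. The kernel $\Coh_Z(X)$ of the localization $\Coh(X)\to\Coh(U)$ is $\colim_n\Coh(Z_n)$, by the Artin-Rees lemma. We claim that
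\begin{equation}\label{col}
\colim_nG^{\Sel}(Z_n)\to K^{\Sel}(\Coh_Z(X))
\end{equation}
is a $p$-equivalence.

It is a $K(1)$-equivalence because K-theory preserves filtered colimits. All the categories involved are tame by Corollary \ref{tame}; for $\Coh_Z(X)$ use the localization sequence. Let $\cC$ be tame and $M=\THH(\cC)$. By \eqref{tcseq}, \eqref{norm} and Lemma \ref{tate}(a), there is a natural fiber sequence
\[\Sigma(M^\flat)_{h\bT}\w W\to K^{\Sel}(\cC)\w W\to\Sigma(M^\sharp)_{h\bT}\w W.\]
Its outer terms preserve filtered colimits in $\cC$. So \eqref{col} is also a $W$-equivalence, which proves the claim. It follows that
\[DG^{\Sel}(U)\simeq\Fib\big(DG^{\Sel}(X)\to\lim\nolimits_nDG^{\Sel}(Z_n)\big).\]

By the projection formula, the diagram $DG^{\Sel}(X)\to\{DG^{\Sel}(Z_n)\}_n$ is a module over the diagram of rings $K^{\Sel}(X)\to\{K^{\Sel}(Z_n)\}_n$. The trace of $X$ is a point of its limit. It therefore defines a map of diagrams, with components $\delta_X$ and $\delta_{Z_n}$. These are equivalences by the proper case. Passing to fibers gives $K^{\Sel}_c(U)\simeq DG^{\Sel}(U)$.
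\end{proof}

Corollary \ref{self} follows because $\Coh(X)=\Perf(X)$ when $X$ is regular.

\begin{proof}[Proof of Corollary \ref{fiber}]
The map is the one to $\Phi(X)$ induced by $K(X)^\w_p\to K^{\Sel}(X)$, followed by the equivalences of Lemma \ref{phi} and Theorem \ref{away}. Its fiber is that of $K(X)^\w_p\to K^{\Sel}(X)$. By \cite[Theorems 1.1 and 1.2]{CM}, the map from K-theory to uncompleted Selmer K-theory is a $p$-local isomorphism in degrees $\ge\max(\dim X-1,0)$. So the $p$-completed fiber has no homotopy in degrees $\ge\dim X+1$.
\end{proof}

\end{document}
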